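\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
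\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title[Rigidity of submanifolds of symmetric spaces]
{Rigidity of submanifolds of symmetric spaces with small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected submanifold of codimension less than $r/3$ in a simply connected irreducible symmetric space of rank $r$ is determined by its induced metric, up to an ambient isometry. The result is local and needs no assumption on the second fundamental form. In slightly smaller codimension, the conformal class of the metric suffices. For each fixed codimension $p$, we prove rigidity under the optimal condition $r>p$, with finitely many exceptional ambient spaces. For hypersurfaces of irreducible symmetric spaces of non-constant curvature, again with finitely many exceptions, rigidity can fail only for hypersurfaces of complex space forms that have a ruled open part.
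\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

Two basic questions of submanifold geometry are which metrics can be induced on submanifolds of a given ambient space, and in how many ways. For real space forms the second question has classical answers. By the Beez--Killing theorem, a hypersurface whose shape operator has rank at least three is determined by its metric. Allendoerfer \cite{A} extended this to higher codimension under a condition on the type number, and Sbrana and Cartan described the deformable hypersurfaces. An account of this theory is given in \cite{DT}.

In other symmetric spaces the Gauss equation has an additional unknown, namely the position of the tangent space relative to the ambient curvature tensor. This position need not be intrinsic. Li, Vrancken, Wang and Yao \cite{LVWY} classified the hypersurfaces of constant sectional curvature in $\mathbb H^2\times\mathbb H^2$. They found that the single metric of curvature $-1/2$ has local realizations depending on arbitrary functions, and that it occurs both with constant and with non-constant product angle function. Similarly, Nikolayevsky and Park \cite{NP} found a large family of hypersurfaces of $\mathrm{SU}(3)/\mathrm{SO}(3)$ which are all locally isometric to $\CC P^2$.

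Most of the known results concern a particular intrinsic geometry or a particular ambient space. Kim, Nikolayevsky and Tojeiro classified the hypersurfaces of constant curvature in products of two space forms \cite{KNT1} and the locally symmetric hypersurfaces of all symmetric spaces \cite{KNT2}. Jimenez and Tojeiro \cite{JT} studied deformable hypersurfaces of $\mathbb H^k\times\mathbb S^{n-k+1}$. In complex projective spaces, complex submanifolds are rigid by Calabi's theorem \cite{C}, and real hypersurfaces are rigid under assumptions on the type number \cite{ST,TKK}. Our aim is to treat arbitrary metrics in symmetric spaces of arbitrary rank.

All manifolds below are connected and all maps are smooth. By a \emph{symmetric space} we mean a simply connected Riemannian symmetric space without Euclidean factor. We write $r(\bar M)$ for the least rank of an irreducible factor of $\bar M$. An isometric immersion $f:M\to\bar M$ is \emph{rigid} if every isometric immersion $M\to\bar M$ has the form $g\circ f$ for an isometry $g$ of $\bar M$.

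Our first main result says that in small codimension every submanifold is rigid, and that its metric also determines the ambient space.

\begin{theorem}\label{thm:1.1}
Let $f:M\to\bar M$ and $f':M\to\bar M'$ be immersions of codimension at most $p$ into symmetric spaces, and let $r=\min\{r(\bar M),r(\bar M')\}$.
\begin{enumerate}
\item[(1)] If $r>3p$ and $f,f'$ induce the same metric, then $f'=g\circ f$ for a unique isometry $g:\bar M\to\bar M'$.
\item[(2)] If $r>3p+2$ and $f,f'$ induce conformal metrics, then $f'=g\circ f$ for a unique homothety $g:\bar M\to\bar M'$.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) No completeness, analyticity or nondegeneracy is assumed, so the theorem applies to every connected open part of $M$.

(ii) The main step is pointwise. The curvature tensor of $M$ at one point determines the position of the tangent space at that point (Proposition \ref{prop:5.1}). Thus every analogue of the product angle function is intrinsic in this range.
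\end{remark}

Our second main result gives the optimal relation between rank and codimension, up to finitely many ambient spaces.

\begin{theorem}\label{thm:1.2}
Fix $p\ge1$. Up to homothety, only finitely many irreducible symmetric spaces of rank greater than $p$ contain a non-rigid submanifold of codimension $p$.
\end{theorem}

\begin{remark}
(i) Infinitely many irreducible symmetric spaces of rank exactly $p$ contain compact non-rigid submanifolds of codimension $p$ (Example \ref{ex:bump}).

(ii) Exceptions do occur. The hypersurfaces of \cite{NP} mentioned above are not rigid, and $\mathrm{SU}(3)/\mathrm{SO}(3)$ has rank two. By Theorem \ref{thm:1.1}, all exceptions have rank at most $3p$. We do not determine them, and we do not claim that the factor $3$ is optimal.
\end{remark}

Our third main result adds the spaces of rank one in the case of hypersurfaces. A real hypersurface of a complex space form is \emph{ruled} if it is foliated by open parts of totally geodesic complex hypersurfaces.

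\begin{theorem}\label{thm:1.3}
Let $\bar M$ be an irreducible symmetric space of non-constant curvature. Up to homothety, exclude finitely many such spaces, all of rank at most three. Then for every hypersurface $M$ of $\bar M$, either
\begin{enumerate}
\item[(1)] $M$ is rigid; or
\item[(2)] $\bar M$ is a complex projective or complex hyperbolic space, and a nonempty open part of $M$ is ruled.
\end{enumerate}
\end{theorem}

\begin{remark}
Ruled hypersurfaces are indeed locally deformable (Example \ref{ex:ruled}). The case of complex space forms overlaps with \cite{ST,TKK} and is included for completeness.
\end{remark}

Rigidity also restricts the metrics that can occur.

\begin{corollary}\label{cor:1.4}
Let $f:M\to\bar M$ be an isometric immersion of codimension $p\ge1$. Suppose that $r(\bar M)>3p$, or that $\bar M$ is irreducible of rank greater than $p$ and is not an exception in Theorem \ref{thm:1.2}. Then:
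\begin{enumerate}
\item[(1)] Every isometry between connected open subsets of $M$ is induced by an isometry of $\bar M$. If $M$ is intrinsically homogeneous, then $f(M)$ is an orbit of a group of isometries of $\bar M$.
\item[(2)] $M$ is not locally symmetric. In particular, it does not have constant sectional curvature.
\end{enumerate}
\end{corollary}

For $p=1$, part (2) falls under the classification in \cite{KNT2}.

The proof of Theorem \ref{thm:1.1} starts from the fact that a linear subspace of codimension less than the rank is transversal to a maximal flat through one of its own regular vectors. For tangent spaces of totally geodesic submanifolds, a related transversality property underlies the theorem of Berndt and Olmos \cite{BO} that the index is at least the rank. We deduce that an isometry between two submanifolds preserves commuting pairs of tangent vectors, and then that its differential extends to an isomorphism of the ambient curvature tensors. That commuting pairs determine a linear map in this way is a familiar theme in matrix theory \cite{W}. We also use the flat bilinear forms of Cartan and Moore \cite{M}, applied here to the isotropy representation.

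Sect.~\ref{sect:2} fixes notation, and Sect.~\ref{sect:3} gives non-rigid examples. Sect.~\ref{sect:4} contains the transversality lemma. Theorem \ref{thm:1.1} and Corollary \ref{cor:1.4} are proved in Sect.~\ref{sect:5}. Theorems \ref{thm:1.2} and \ref{thm:1.3} require a separate study of Grassmannians, which occupies Sect.~\ref{sect:6}.

\section{Preliminaries}\label{sect:2}

\subsection{The geometric structure of a symmetric space}

We use the following standard facts \cite{H}. Let $\fp$ be a tangent space of $\bar M$, and write $\bar R(X,Y,Z,W)=\ip{\bar R(X,Y)Z,W}$. The operators $\bar R(X,Y)$ span the Lie algebra $\fk\subset\mathfrak{so}(\fp)$ of the holonomy group $K$. As there is no Euclidean factor, $\fk$ consists of all skew-symmetric derivations of $\bar R$. A linear isometry between tangent spaces of symmetric spaces is called an \emph{isomorphism} if it preserves the curvature tensors. Every isomorphism is the differential of a unique isometry.

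For a multilinear map applied to subspaces, an expression such as $\fk L$ or $\bar R(L,L)$ denotes the real linear span of the values. Vectors $X,Y$ \emph{commute} if $\bar R(X,Y)=0$. By the symmetry of $\bar R$, this is equivalent to $\ip{aX,Y}=0$ for all $a\in\fk$. Hence the centralizer of $X$ is $\fz(X)=(\fk X)^\perp$.

A maximal abelian subspace $\fa\subset\fp$ gives an orthogonal root decomposition $\fp=\fa\oplus\bigoplus_{\lambda>0}\fp_\lambda$. For $X\in\fa$,
\begin{equation}\label{eq:roots}
\fk X=\bigoplus_{\lambda(X)\ne0}\fp_\lambda,\qquad
\fz(X)=\fa\oplus\bigoplus_{\lambda(X)=0}\fp_\lambda .
\end{equation}
The vector $X$ is \emph{regular} if $\fz(X)=\fa$.

\begin{lemma}\label{lem:span}
If $0\ne\eta\in\fa$, then the roots $\lambda$ with $\lambda(\eta)\ne0$ span a space of dimension at least $r(\bar M)$.
\end{lemma}

\begin{proof}
The reflection in one of these roots preserves their span. The reflection in any other root fixes $\eta$ and so permutes them. Thus the span is a nonzero subspace invariant under the Weyl group, and it contains the root system of an irreducible factor.
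\end{proof}

\subsection{Pairs of isometric immersions}

Let $f:M\to\bar M$ and $f':M\to\bar M'$ be isometric immersions, with second fundamental forms $\alpha$ and $\alpha'$. At $x\in M$, put $\fp=T_{f(x)}\bar M$ and $\fp'=T_{f'(x)}\bar M'$. We identify $T_xM$ with its image $U\subset\fp$, and write $X'=f'_*X\in U'\subset\fp'$. Give $\fp\oplus\fp'$ the indefinite inner product
\[
\iip{(X_1,X_2),(Y_1,Y_2)}=\ip{X_1,Y_1}-\ip{X_2,Y_2}.
\]
We use the same notation on any direct sum of two Euclidean spaces. Set $\beta=(\alpha,\alpha')$ and
\[
T(X,Y,Z,W)=\bar R(X,Y,Z,W)-\bar R'(X',Y',Z',W'),\qquad X,Y,Z,W\in U.
\]
Subtracting the two Gauss equations gives
\begin{equation}\label{eq:gauss}
T(X,Y,Z,W)=\iip{\beta(X,Z),\beta(Y,W)}-\iip{\beta(X,W),\beta(Y,Z)}.
\end{equation}

We say that $f$ and $f'$ are \emph{matched} at $x$ if $X\mapsto X'$ extends to an isomorphism $\Phi_x:\fp\to\fp'$. The set of such points is closed, because the orthogonal group is compact.

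\begin{lemma}\label{lem:int}
Suppose that at every point $f,f'$ are matched and $U+\bar R(U,U)U=\fp$. Then $\Phi$ is unique and smooth. For $X\in TM$, the operator $a_X=\Phi^{-1}\bar\nabla_X\Phi$ belongs to $\fk$ and satisfies
\begin{equation}\label{eq:aX}
a_XY=\Phi^{-1}\alpha'(X,Y)-\alpha(X,Y)\in U^\perp,\qquad Y\in U.
\end{equation}
If all $a_X$ vanish, then $f'=g\circ f$ for a unique isometry $g$.
\end{lemma}

\begin{proof}
The identities $\Phi X=X'$ and $\Phi\bar R(X,Y)Z=\bar R'(X',Y')Z'$, for $X,Y,Z\in U$, determine $\Phi$ and show that it is smooth. Since $\Phi$ preserves the metrics and the curvature tensors, which are parallel, $a_X$ is a skew-symmetric derivation of $\bar R$. Differentiating $\Phi Y=Y'$ gives \eqref{eq:aX}.

Suppose that $\Phi$ is parallel, and let $g$ be the isometry with differential $\Phi_{x_0}$ at one point $f(x_0)$. For every curve $c$ starting at $x_0$, the curves $g\circ f\circ c$ and $f'\circ c$ have the same initial point and the same development in the tangent space there. Hence they coincide. Uniqueness of $g$ follows from that of $\Phi_{x_0}$.
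\end{proof}

\subsection{Flat bilinear forms}

Let $\gamma:V_1\times V_2\to H$ be bilinear, where $H$ has a nondegenerate inner product. The form $\gamma$ is \emph{flat} if
\[
\iip{\gamma(a,X),\gamma(b,Y)}=\iip{\gamma(b,X),\gamma(a,Y)}.
\]
The elements $a\in V_1$ for which $\gamma_a=\gamma(a,\cdot)$ has maximal rank form an open dense set. A subspace of $H$ is \emph{null} if the inner product vanishes on it.

\begin{lemma}[Moore \cite{M}]\label{lem:moore}
Let $\gamma$ be flat and let $\gamma_a$ have maximal rank, with kernel $L$ and image $I$. Then $\gamma(V_1,L)\subset I\cap I^\perp$.
\end{lemma}

\begin{proof}
Let $X\in L$ and $b\in V_1$. Flatness gives $\gamma(b,X)\perp I$. Also, $\gamma(b,X)=\tau^{-1}\gamma(a+\tau b,X)$ lies in the image of $\gamma_{a+\tau b}$, and this image tends to $I$ as $\tau\to0$.
\end{proof}

\section{Some non-rigid examples}\label{sect:3}

Both examples adapt classical constructions in Euclidean space.

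\begin{example}\label{ex:bump}
Let $\bar M$ be the Grassmannian of oriented $p$-planes in $\R^{p+l}$, with $l>p$. It is irreducible of rank $p$. The reflection $\rho$ in a hyperplane of $\R^{p+l}$ fixes the Grassmannian $\Sigma$ of that hyperplane, which has codimension $p$. Choose small nonzero normal fields $\nu_1,\nu_2$ along $\Sigma$ with disjoint supports, and put
\[
f=\exp(\nu_1+\nu_2),\qquad f'=\exp(\nu_1-\nu_2).
\]
Near each point, $f'$ equals $f$ or $\rho\circ f$. So these embeddings of $\Sigma$ induce the same metric.

An isometry $g$ with $f'=g\circ f$ would fix an open part of $\Sigma$. The isotropy group acts on $p\times l$ matrices by $X\mapsto aXb^{-1}$, with $a,b$ orthogonal. It follows that $g$ is the identity or $\rho$, and neither satisfies $f'=g\circ f$. Thus $f$ is not rigid.
\end{example}

\begin{example}\label{ex:ruled}
Let $l\ge2$, let $c(t)$ be a curve in $\CC^l\setminus\{0\}$, and let $F(t)\in\mathrm U(l+1)$ solve
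\[
F^{-1}\dot F=\begin{pmatrix}0&-c\\ c^*&0\end{pmatrix}.
\]
Where $c^*x\ne0$, the map $f(t,[x])=[F(t)(x,0)]$ is a ruled hypersurface of $\CC P^l$, and every ruled hypersurface is locally of this form. The induced metric is
\[
g_{\CC P^{l-1}}+\frac{|c(t)^*x|^2}{|x|^2}\,dt^2 .
\]
It is unchanged if $c$ is replaced by $\tilde c=e^{i\vartheta(t)}c$.

If the two immersions are congruent, the congruence is holomorphic, and it lifts to a constant unitary matrix $g$. Then $\tilde F^{-1}gF=\operatorname{diag}(a(t)I,b(t))$. Comparing the diagonal blocks of $F^{-1}\dot F$ shows that $a,b$ are constant, and hence so is $\vartheta$. Non-constant functions $\vartheta$ therefore give nontrivial deformations. The same construction works in $\CC H^l$.
\end{example}

\section{Subspaces of codimension less than the rank}\label{sect:4}

In this section $r=r(\bar M)$, and $L\subset\fp$ is any linear subspace of codimension less than $r$.

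\begin{lemma}\label{lem:trans}
The regular vectors $X\in L$ such that $\fz(X)+L=\fp$ form a nonempty open subset of $L$.
\end{lemma}

\begin{proof}
Fix a maximal abelian subspace $\fa$. The condition on $X$ says that $\bar R(X,\cdot)|_L$ has rank $\dim\fp-\dim\fa$, the largest possible value. So it is open, and we only need one such $X$.

Call a \emph{face} any intersection of kernels of roots, including $\fa$ itself. For each of the finitely many faces $\fc$, the function $h\mapsto\dim(h\fc\cap L)$ is upper semicontinuous on $K$. It is therefore locally constant on an open dense set. Replacing $\fa$ by a translate, we may assume that all these functions are constant near the identity.

Put $\fa_0=\fa\cap L$ and $N=L^\perp$. Choose $X\in\fa_0$ such that every root vanishing at $X$ vanishes on $\fa_0$. Let $\fc$ be the smallest face containing $X$, and let $\fz=\fz(X)$. Then $\fc\cap L=\fa_0$. Every vector in $\fz$ commutes with $\fc$, and all vectors of $\fc$ near $X$ have centralizer $\fz$. Set
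\[
s=\dim(N\cap\fc^\perp),\qquad t=\dim\fa-\dim\fc .
\]
Since $s=\dim N-\dim\fc+\dim\fa_0$ and $\dim N\ge\dim\fa-\dim\fa_0$, we have $s\ge t$. It suffices to prove $s=0$, for then $\fc=\fa$, the vector $X$ is regular, and $\fa+L=\fp$.

Let $a\in\fk$. The spaces $\fc\cap e^{-\tau a}L$ have constant dimension for small $\tau$. Hence there is a smooth curve $X(\tau)\in\fc$ with $X(0)=X$ and $e^{\tau a}X(\tau)\in L$. Differentiation gives $aX\in L+\fc$. Taking orthogonal complements, we obtain $N\cap\fc^\perp\subset\fz$. For $h$ near the identity, the same argument applies to $h^{-1}L$ and a vector of $\fc\cap h^{-1}L$ near $X$. Thus
\begin{equation}\label{eq:inz}
(h^{-1}N)\cap\fc^\perp\subset\fz,
\end{equation}
and the space on the left has constant dimension $s$.

Suppose that $0\ne\eta\in N\cap\fc^\perp$. By \eqref{eq:inz}, for every $a\in\fk$ there is a smooth curve $\eta(\tau)\in\fz$ with $\eta(0)=\eta$ and $e^{\tau a}\eta(\tau)\in N$. Therefore $\fk\eta\subset N+\fz$. If $\pi$ is the orthogonal projection onto $\fz^\perp$, it follows that
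\[
\dim\pi(\fk\eta)\le\dim\pi(N)\le\dim N-s .
\]

On the other hand, $\fc+\R\eta$ is abelian. Use the roots of a maximal abelian subspace containing it. By \eqref{eq:roots}, $\pi(\fk\eta)$ is the sum of the $\fp_\lambda$ with $\lambda(\eta)\ne0$ and $\lambda(X)\ne0$. The roots with $\lambda(X)=0$ vanish on $\fc$, because their root spaces lie in $\fz$. So they span a space of dimension at most $t$. Lemma \ref{lem:span} now gives $\dim\pi(\fk\eta)\ge r-t$. Hence $\dim N\ge r+s-t\ge r$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:form}
Let $L\subset U\subset\fp$, and let $\sigma$ be a skew-symmetric bilinear form on the subspace $U$. If $\sigma$ vanishes on $L\times L$ and on all commuting pairs in $U$, then $\sigma=0$.
\end{lemma}

\begin{proof}
For $X$ as in Lemma \ref{lem:trans}, we have $U=L+(\fz(X)\cap U)$, so $\sigma(X,U)=0$. Such vectors span $L$, and therefore $\sigma(L,U)=0$. Finally, $\sigma$ vanishes on the abelian subspace $\fz(X)\cap U$.
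\end{proof}

\begin{lemma}\label{lem:gap}
\begin{enumerate}
\item[(1)] If $a\in\fk$ and $\ip{aL,L}=0$, then $a=0$.
\item[(2)] $\bar R(L,L)=\fk$ and $\fk L=\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{lem:form} to $U=\fp$ and $\sigma(X,Y)=\ip{aX,Y}$.

The curvature operator is symmetric on $\Lambda^2\fp$ and has image $\fk$, so it is invertible on $\fk$. If $a\in\fk$ is orthogonal to $\bar R(L,L)$, then $\bar R(a)\in\fk$ is orthogonal to $\Lambda^2L$. By (1), $\bar R(a)=0$, and hence $a=0$.

If $\xi\perp\fk L$, then $\xi$ commutes with $L$. For $X$ as in Lemma \ref{lem:trans}, it lies in the abelian subspace $\fz(X)$. So it commutes with $\fz(X)+L=\fp$, which forces $\xi=0$.
\end{proof}

Taking $L=U$ in Lemma \ref{lem:gap} and using Lemma \ref{lem:int}, we obtain the following.

\begin{proposition}\label{prop:match}
Two isometric immersions of codimension less than $r(\bar M)$ which are matched at every point differ by a unique ambient isometry.
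\end{proposition}

\section{Proof of Theorem \ref{thm:1.1}}\label{sect:5}

The next statement is purely algebraic.

\begin{proposition}\label{prop:5.1}
Let $X\mapsto X'$ be a linear isometry between subspaces $U\subset\fp$ and $U'\subset\fp'$ of codimension at most $p$, and define $T$ as in Sect.~\ref{sect:2}. Let $q\ge2p$. Suppose that for each $X\in U$ there is a subspace $L_X$ of codimension at most $q$ in $U$ such that
\begin{equation}\label{eq:hyp}
T(X,U,L_X,L_X)=0 .
\end{equation}
If $r(\bar M)$ and $r(\bar M')$ exceed $p+q$, then $X\mapsto X'$ extends to an isomorphism $\fp\to\fp'$.
\end{proposition}

\begin{proof}
The results of Sect.~\ref{sect:4} apply to all subspaces of $\fp$ and $\fp'$ of codimension at most $p+q$. In particular, they apply in codimension at most $3p$.

\smallskip
{\bf Step 1}: $T=0$.

Let $X,Y\in U$ commute. By \eqref{eq:hyp}, the element $a=\bar R'(X',Y')$ of $\fk'$ satisfies $\ip{aL_X',L_X'}=0$. Lemma \ref{lem:gap} gives $a=0$, so $T(X,Y,\cdot,\cdot)=0$.

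Now fix arbitrary $Z,W\in U$. By the symmetry of $T$ in pairs, the form $T(Z,W,\cdot,\cdot)$ vanishes on commuting pairs. It also vanishes on $L_Z\times L_Z$. By Lemma \ref{lem:form}, it is zero.

\smallskip
{\bf Step 2}: The Lie algebras $\fk$ and $\fk'$ are isomorphic.

By Lemma \ref{lem:gap}, the map $a\mapsto\ip{a\cdot,\cdot}|_{U\times U}$ is injective on $\fk$. Its image is spanned by the restrictions of the forms $\bar R(X,Y,\cdot,\cdot)$ with $X,Y\in U$. The same holds for $\fk'$. By Step 1, there is a linear bijection $a\mapsto a'$ from $\fk$ to $\fk'$ with
\begin{equation}\label{eq:comp}
\ip{aX,Y}=\ip{a'X',Y'},\qquad X,Y\in U .
\end{equation}
Let $N,N'$ be the orthogonal complements of $U,U'$, and define
\[
\gamma:\fk\times U\to N\oplus N',\qquad\gamma(a,X)=\big((aX)^\perp,(a'X')^\perp\big).
\]
By \eqref{eq:comp}, $\ip{aX,bY}-\ip{a'X',b'Y'}=\iip{\gamma(a,X),\gamma(b,Y)}$. Skew-symmetrizing in $a,b$ gives
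\[
\ip{([a,b]'-[a',b'])X',Y'}=\iip{\gamma(a,X),\gamma(b,Y)}-\iip{\gamma(b,X),\gamma(a,Y)}.
\]
The right side vanishes for $X,Y\in\ker\gamma_a$, and $(\ker\gamma_a)'$ has codimension at most $3p$ in $\fp'$. By Lemma \ref{lem:gap}, $[a,b]'=[a',b']$. The same identity now shows that $\gamma$ is flat.

\smallskip
{\bf Step 3}: The normal spaces can be identified.

Let $\gamma_a$ have maximal rank, and put $\Lambda_a=\gamma(\fk,\ker\gamma_a)$. By Lemma \ref{lem:moore}, $\Lambda_a$ is null, so its projections to $N$ and $N'$ are injective. By Lemma \ref{lem:gap}(2), they are surjective. Thus $\Lambda_a$ is the graph of an isometry $N\to N'$, and $\Lambda_a^\perp=\Lambda_a$. Lemma \ref{lem:moore} then gives $\gamma_a(U)=\Lambda_a$. In particular, $\ker\gamma_a$ has codimension at most $p$ in $U$.

If $\gamma_b$ also has maximal rank, then $L=\ker\gamma_a\cap\ker\gamma_b$ has codimension at most $3p$ in $\fp$. So $\gamma(\fk,L)\subset\Lambda_a\cap\Lambda_b$ still projects onto $N$, and $\Lambda_a=\Lambda_b$. By density, all values of $\gamma$ lie in the graph of one isometry $N\to N'$. Together with $X\mapsto X'$, it defines a linear isometry $\Phi:\fp\to\fp'$ such that $\Phi(aX)=a'\Phi X$ for all $a\in\fk$ and $X\in U$.

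\smallskip
{\bf Step 4}: $\Phi$ is an isomorphism.

The operator $E_a=\Phi^{-1}a'\Phi-a$ vanishes on $U$. Applying $[a,b]'=[a',b']$ to $X'$, we get
\[
E_a(bX)=E_b(aX),\qquad a,b\in\fk,\ X\in U .
\]
Hence $E_a$ vanishes on $\fk L$, where $L=\{X\in U: aX\in U\}$. This subspace has codimension at most $2p$ in $\fp$, so $\fk L=\fp$ and $E_a=0$. Therefore $\Phi^{-1}\fk'\Phi=\fk$, and the curvature tensor $S=\bar R-\Phi^*\bar R'$ takes values in $\fk$.

By Step 1 and Lemma \ref{lem:gap}(1), $S(X,Y)=0$ for $X,Y\in U$. By symmetry, $\ip{S(Z,W)U,U}=0$ for all $Z,W\in\fp$. Another application of Lemma \ref{lem:gap}(1) gives $S=0$.
\end{proof}

\noindent{\bf Completion of the proof of Theorem \ref{thm:1.1}}.

(1) By \eqref{eq:gauss}, condition \eqref{eq:hyp} holds with $L_X=\ker\beta(X,\cdot)$ and $q=2p$. So $f,f'$ are matched everywhere, and Proposition \ref{prop:match} applies.

(2) Let the metric induced by $f'$ be $e^{2\rho}$ times the one induced by $f$. Fix $x\in M$, and multiply the metric of $\bar M'$ by the constant $e^{-2\rho(x)}$. The induced metrics now agree at $x$. Their curvature tensors at $x$ differ by the Kulkarni--Nomizu product of the metric with a symmetric form $P$. Hence \eqref{eq:hyp} holds with $q=2p+2$, if $L_X$ is the common kernel of $\beta(X,\cdot)$, $\ip{X,\cdot}$ and $P(X,\cdot)$.

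By Proposition \ref{prop:5.1}, the rescaled space $\bar M'$ is isometric to $\bar M$. Comparing the norms of the curvature tensors shows that $\rho(x)$ does not depend on $x$. Now apply (1). \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:1.4}}.

Under either hypothesis, $p<r(\bar M)$ and all submanifolds of codimension $p$ are rigid. Comparing $f$ with $f\circ\sigma$, for a local isometry $\sigma$ of $M$, gives (1).

Suppose that $M$ is locally symmetric. The geodesic symmetry at $x$ is induced by an isometry $g$ with $dg=-1$ on $U$. Since $\bar R(U,U)U=\fp$ by Lemma \ref{lem:gap}, we have $dg=-1$ on $\fp$. Thus $\alpha(X,Y)=\alpha(-X,-Y)=-\alpha(X,Y)$, and $M$ is totally geodesic. But then $\bar R(U,U)U\subset U$, a contradiction. \qed

\section{Proofs of Theorem \ref{thm:1.2} and Theorem \ref{thm:1.3}}\label{sect:6}

By Cartan's classification, all but finitely many irreducible symmetric spaces of a given rank $k$ are Grassmannians of $k$-planes in $\F^{k+l}$, with $l>k$, or their noncompact duals. Here $\F$ denotes the real numbers, the complex numbers or the quaternions, and real planes are oriented.

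In this section $\bar M=\bar M'$ is such a space, $(k,\F)\ne(1,\R)$, and $f,f'$ are isometric immersions of codimension $p$. We put $d=\dim_\R\F$. Dimensions are real, and \emph{bounded} means bounded in terms of $k$ and $p$ only. We assume throughout that $l$ is sufficiently large in terms of $k$ and $p$.

\subsection{Submanifolds of Grassmannians}

After scaling, $\fp$ is the space of $k\times l$ matrices over $\F$, with $\ip{X,Y}=\re\tr XY^*$ and
\begin{equation}\label{eq:Rmat}
\varepsilon\bar R(X,Y)Z=(XY^*-YX^*)Z+(ZY^*)X-(ZX^*)Y,\qquad\varepsilon=\pm1 .
\end{equation}
The algebra $\cA$ of $k\times k$ matrices acts on the left, and $\ip{aX,Y}=\ip{a,YX^*}$. Let $\fs\subset\cA$ be the space of skew-Hermitian matrices, and put $\omega(X,Y)=XY^*-YX^*\in\fs$. Then
\begin{equation}\label{eq:R4}
\varepsilon\bar R(X,Y,Z,W)=\tfrac12\ip{\omega(X,Y),\omega(W,Z)}+\ip{ZY^*,WX^*}-\ip{ZX^*,WY^*}.
\end{equation}
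These objects are invariant under $K$, so they define parallel bundles and tensors on $\bar M$. The real algebra $\cA_0$ generated by $\fs$ equals $\cA$, except for $(k,\F)=(2,\R)$, where $\cA_0\cong\CC$. In all cases it is simple.

\begin{lemma}\label{lem:theta}
There is a parallel isomorphism of bundles of $*$-algebras $\theta:f^*\cA_0\to f'^*\cA_0$ such that $\theta\,\omega(X,Y)=\omega(X',Y')$ for all $X,Y\in TM$.
\end{lemma}

\begin{proof}
Work first at one point. If $L\subset\fp$ has bounded codimension, then $\omega(L,L)=\fs$. Indeed, if $a\in\fs$ is orthogonal to $\omega(L,L)$, then $aL\perp L$, so $X\mapsto aX$ has bounded rank. For $a\ne0$ this rank is at least $l$.

Let $\Omega(X,Y)=(\omega(X,Y),\omega(X',Y'))\in\fs\oplus\fs$, and let $V=\Omega(U,U)$. Choose a bounded number of vectors $X_i$ with $V=\sum_i\Omega(X_i,U)$. The subspace
\[
L=\{Z\in U:\ ZX_i^*=0,\ Z'X_i'^*=0,\ \beta(X_i,Z)=0\text{ for all }i\}
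\]
has bounded codimension. By \eqref{eq:gauss} and \eqref{eq:R4}, $\Omega(L,L)\subset V\cap V^\perp$. This null space projects onto $\fs$, so it equals its orthogonal complement, and hence equals $V$. Thus $V$ is the graph of an isometry $\theta:\fs\to\fs$, and
\begin{equation}\label{eq:theta}
\ip{aX,Y}=\ip{\theta(a)X',Y'},\qquad a\in\fs,\ X,Y\in U .
\end{equation}

Let $\mathcal B\subset\cA_0\oplus\cA_0$ be the unital algebra generated by $V$. It projects onto both factors. Let $D=\{(X,X'):X\in U\}$. The subspace $D_0=\{z\in D:\mathcal Bz\subset U\oplus U'\}$ has bounded codimension in $D$, so it is nonzero. By \eqref{eq:theta}, the generators of $\mathcal B$ map $D_0$ into $D$, and hence into $D_0$. Therefore $\mathcal B$ contains neither $(1,0)$ nor $(0,1)$. As $\cA_0$ is simple, both projections of $\mathcal B$ are injective. So $\theta$ extends to an algebra isomorphism. It commutes with $*$, since it does so on the generators.

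The identity $\theta\,\omega(Y,Z)=\omega(Y',Z')$ shows that $\theta$ is smooth on $M$. Differentiating it gives $(\bar\nabla_X\theta)\,\omega(Y,Z)=0$ for $Y,Z\in\ker\beta(X,\cdot)$. These values of $\omega$ span $\fs$, so $\theta$ is parallel.
\end{proof}

We identify the two algebra bundles by $\theta$. At each point, the matrix models can be chosen so that $\theta$ is the identity. For $(k,\F)=(2,\R)$, use a reflection in $\mathrm O(2)$ if necessary. In the other cases, two $*$-representations of the simple algebra $\cA$ of equal dimension are orthogonally equivalent, and such an equivalence preserves \eqref{eq:Rmat}. With this choice,
\[
\Delta(X,Y)=XY^*-X'Y'^*
\]
is a symmetric bilinear form on $U$ with values in the traceless Hermitian matrices.

\begin{lemma}\label{lem:k3}
If $k\ge3$ and $p<k$, then $f,f'$ are matched at every point.
\end{lemma}

\begin{proof}
A proper $\cA$-submodule of $\fp$ has codimension at least $dk$, so $\cA U=\fp$. At a point where $\Delta=0$, the rule $\sum a_iX_i\mapsto\sum a_iX_i'$ therefore defines an $\cA$-linear isometry. It is an isomorphism by \eqref{eq:Rmat}. We assume that the open set $O=\{\Delta\ne0\}$ is nonempty and derive a contradiction.

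The bundle $\cV=f^*T\bar M\oplus f'^*T\bar M$ is an $\cA$-module with a compatible connection. We regard its elements as $k\times2l$ matrices. The vectors $\hat X=(X,X')$ form a subbundle $D$, and
\begin{equation}\label{eq:hat}
\bar\nabla_X\hat Y=\widehat{\nabla_XY}+\beta(X,Y),\qquad\iip{\beta(X,Y),D}=0 .
\end{equation}
For an orthogonal projection $e\in\cA$ of rank one over $\F$, put $L=\{\hat X\in D:e\hat X=0\}$ and $\cL=\cA L$.

\smallskip
{\bf Step 1}: Choice of a point and a projection.

By semicontinuity, we can choose $x\in O$ and $e=u^*u$, with $u\in\F^k$ a unit row, such that $\dim L$ and $\dim\cL$ are constant near $(x,e)$. Let $\cP=\Delta(U,U)\ne0$ at $x$. After a small change of $e$, we may also assume that
\begin{enumerate}
\item[(a)] $u\Delta u^*\ne0$;
\item[(b)] the map $P\mapsto(1-e)P(1-e)$ has rank at least $\min\{2,\dim\cP\}$ on $\cP$.
\end{enumerate}
Indeed, each condition fails only on a proper real algebraic subset of the projective space. For (b), note that two independent quadratic forms remain independent on a suitable set of two vectors, and that these vectors lie in a hyperplane because $k\ge3$.

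\smallskip
{\bf Step 2}: A dimension count.

For rows $v\in\F^k$, put $\gamma(v,\hat X)=v\hat X\in\F^l\oplus\F^l$. Then
\begin{equation}\label{eq:gram}
\iip{\gamma(v,\hat X),\gamma(w,\hat Y)}=\re\big(v\Delta(X,Y)w^*\big).
\end{equation}
Since $\Delta$ has Hermitian values, $\gamma$ is flat. The map $\gamma_u$ has kernel $L$, and its rank is maximal by Step 1. Let $I$ be its image, and let $\Lambda=\gamma(\F^k,L)$. This is a left $\F$-subspace, and $\cL$ consists of the matrices whose rows lie in $\Lambda$. By Lemma \ref{lem:moore}, $\Lambda\subset I\subset\Lambda^\perp$.

Write $\dim\Lambda=dl-t$ and $\dim I=dl+j$. Then $j\le t$, and $t$ is a multiple of $d$. By (a), $I$ is not null, so $t>0$. The codimension of $L$ in $(1-e)\cL$ is
\[
\delta=(k-1)(dl-t)-(dkl-p-dl-j)=p+j-(k-1)t\le k-1-(k-2)t .
\]
Since $\delta\ge0$, we conclude that
\begin{equation}\label{eq:delta}
t\le2,\qquad\delta\le1,\qquad\text{and $\delta=1$ implies $t=j=1$ and $\F=\R$.}
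\end{equation}

\smallskip
{\bf Step 3}: The map in (b) has rank at most $\delta$.

Extend $e$ to a field of projections with $\bar\nabla e=0$ at $x$. Then $L$ and $\cL$ are smooth bundles near $x$. The map
\[
b_Z:\cL\to\cV/\cL,\qquad b_Zs=\bar\nabla_Zs\ \bmod\cL,
\]
is tensorial and $\cA$-linear. For sections $\hat Z,\hat W$ of $L$, we have $e\bar\nabla_Z\hat W=0$ at $x$. So $\widehat{[Z,W]}\in L$ at $x$, and $b_Z\hat W=b_W\hat Z$ there.

Let $v,w\in\ker e$ be $\F$-independent columns. Let $z=(z_1,z_2)\in\Lambda$ be such that $\hat Z=vz$ and $\hat W=wz$ lie in $L$. This imposes at most $2\delta$ linear conditions on $z$. The module $\cV/\cL$ is a sum of copies of $\F^k$. By $\cA$-linearity, the components of $b_Z\hat W$ lie in $w\F$ and those of $b_W\hat Z$ lie in $v\F$. Hence both vanish. Extending $\hat W$ to a section of $L$, we get $\bar\nabla_Z\hat W\in(1-e)\cL$ at $x$. By \eqref{eq:hat},
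\begin{equation}\label{eq:betaZW}
\beta(Z,W)\in(1-e)\cL+D .
\end{equation}

The span of the pairs $(\Delta(X,Y),\beta(X,Y))$ has bounded dimension. So each of its elements can be written with a bounded number of terms as
\[
(P,\nu)=\sum_i\big(\Delta(X_i,Y_i),\beta(X_i,Y_i)\big).
\]
Suppose that $\nu\perp(1-e)\cL$. This amounts to at most $\delta$ linear conditions, because $\nu\perp L$ always holds. Since $\dim\Lambda\ge dl-2$, we can choose $z\ne0$ as above so that, in addition,
\[
WX_i^*=0,\qquad W'X_i'^*=0,\qquad\beta(X_i,W)=0\qquad\text{for all }i.
\]
As $z$ is null, $|z_1|=|z_2|\ne0$, and $WZ^*=W'Z'^*=|z_1|^2wv^*$. Now \eqref{eq:R4}, \eqref{eq:gauss} and \eqref{eq:betaZW} give
\[
\varepsilon|z_1|^2\ip{wv^*,P}=\sum_iT(X_i,Z,W,Y_i)=-\iip{\nu,\beta(Z,W)}=0 .
\]
Independent pairs $(v,w)$ are dense in $\ker e\times\ker e$, so $(1-e)P(1-e)=0$. This proves Step 3.

\smallskip
{\bf Step 4}: The contradiction.

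By (b), Step 3 and \eqref{eq:delta}, we have $\dim\cP=\delta=t=j=1$ and $\F=\R$. Thus $\Delta(X,Y)=B(X,Y)P$ for a real symmetric form $B$ and a traceless symmetric matrix $P\ne0$. The rank of $P$ is at least two. The inner product on $I=\Lambda^\perp$ has rank two, so $B$ has rank two by \eqref{eq:gram}.

Let $\Lambda_0$ be the span of the rows of all $\hat X$ with $X\in\ker B$. By \eqref{eq:gram}, $\Lambda_0$ is null and $\gamma(\R^k,D)\subset\Lambda_0^\perp$. The inner product on $\gamma(\R^k,D)$ has the same rank as $P\otimes B$, which is at least four. The inner product on $\Lambda_0^\perp$ has rank $2(l-\dim\Lambda_0)$. Hence $\dim\Lambda_0\le l-2$, and
\[
kl-p-2=\dim\ker B\le k\dim\Lambda_0\le kl-2k .
\]
This contradicts $p<k$.
\end{proof}

\begin{lemma}\label{lem:k2}
If $k\le2$ and $p=1$, then $f,f'$ are matched at every point.
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ be unit normals. For $a\in\fs$, put $v_a=a\xi\in U$, and let $\tilde v_a\in U$ be the vector corresponding to $a\xi'\in U'$. By \eqref{eq:theta},
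\begin{equation}\label{eq:vv}
\ip{aX,bY}-\ip{aX',bY'}=\ip{v_a,X}\ip{v_b,Y}-\ip{\tilde v_a,X}\ip{\tilde v_b,Y}.
\end{equation}
Since $[a,b]\in\fs$, skew-symmetrization gives $v_a\wedge v_b=\tilde v_a\wedge\tilde v_b$.

The map $a\mapsto v_a$ has rank at least $dk-1$, as one sees from a nonzero column of $\xi$. Suppose that $dk\ge4$. Then $v$ and $\tilde v$ have the same kernel, and every line $\R v_a$ is the intersection of two planes $v_a\wedge v_b$. So $\tilde v$ is a constant multiple of $v$, and $\tilde v=\pm v$. In the remaining cases $dk=2$ and $\fs=\R J$ with $J^2=-1$. Then \eqref{eq:vv} with $a=b=J$ again gives $\tilde v=\pm v$.

Choose the sign of $\xi'$ so that $\tilde v=v$. The linear isometry $\Phi$ given by $X\mapsto X'$ and $\xi\mapsto\xi'$ is then $\cA_0$-linear. If $\cA_0=\cA$, it is an isomorphism. It remains to treat $(k,\F)=(2,\R)$.

We first make an observation which holds whenever $dk=2$. Let $A,A'$ be the scalar second fundamental forms. Put $V=J\xi$, and let $\cD$ be the orthogonal complement of $V$ in $U$, which is a complex subspace. The two immersions have the same field $V$ and the same complex structure on $\cD$. Differentiating $V=J\xi$ gives $\ip{\nabla_XV,Y}=A(X,JY)$ for $Y\in\cD$, and similarly for $A'$. Hence
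\begin{equation}\label{eq:AA}
A'-A=\mu\,\ip{V,\cdot}\ip{V,\cdot}
\end{equation}
for a function $\mu$. By \eqref{eq:gauss},
\begin{equation}\label{eq:TD}
T(U,\cD,\cD,\cD)=0,\qquad T(V,Y,Z,V)=\mu A(Y,Z)\quad\text{for }Y,Z\in\cD .
\end{equation}

Now let $(k,\F)=(2,\R)$. Identify $\fp$ with $\CC^l$, and put $Q(X,Y)=\sum_jX_jY_j$. By \eqref{eq:R4}, $\bar R$ is the sum of a tensor depending only on the metric and $J$, and the tensor
\[
\tfrac\varepsilon2\re\big(Q(Y,Z)\overline{Q(X,W)}-Q(Y,W)\overline{Q(X,Z)}\big).
\]
Let $Q'=\Phi^*Q$. In the first equation of \eqref{eq:TD}, replace $Y$ by $iY$ to remove the real part, and then take the part which is complex linear in $Z$. We get
\[
Q(Y,Z)\overline{Q(X,W)}=Q'(Y,Z)\overline{Q'(X,W)},\qquad X\in U,\quad Y,Z,W\in\cD .
\]
Multiplying $Q'$ by a unit complex number does not change its curvature tensor. Since $Q|_{\cD\times\cD}\ne0$, we may thus assume that $Q'=Q$ on $U\times\cD$. If $\kappa=(Q-Q')(V,V)$ is zero, then $\Phi$ is an isomorphism.

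Suppose that the open set $O$ where $f,f'$ are not matched is nonempty. At each of its points $\kappa\ne0$. In a unitary basis ending with $V$, the matrices of $Q$ and $Q'$ are unitary and differ only in the last diagonal entry. The difference of their last columns is orthogonal to all the other columns. Hence $Q(\cD,V)=0$, so $Q$ is nondegenerate on $\cD$ and $|Q(\xi,\xi)|=1$. By \eqref{eq:TD}, $\mu A=\frac\varepsilon2\re(\bar\kappa Q)$ on $\cD$. Thus $A$ is nondegenerate on $\cD$.

However, the unit vectors with $|Q(\xi,\xi)|=1$ form the $K$-invariant submanifold $\{e^{i\tau}y:y\in S^{l-1}\subset\R^l\}$. As $\xi$ stays in it throughout $O$, the derivative $\bar\nabla_X\xi$ is tangent to it. In a model where $\xi$ is real, this means that $A(X,\cdot)$ vanishes on $i(\R^l\cap\xi^\perp)\subset\cD$ for every $X$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1.2}}

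By Theorem \ref{thm:1.1}, we only need to consider ranks $k$ with $p<k\le3p$. After excluding finitely many spaces, $\bar M$ is a Grassmannian or its dual, with $l$ as large as required above. If $k\ge3$, Lemma \ref{lem:k3} shows that any two isometric immersions $f,f':M\to\bar M$ of codimension $p$ are matched everywhere. If $k=2$, then $p=1$, and Lemma \ref{lem:k2} gives the same conclusion. Since $p<k$, Proposition \ref{prop:match} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:1.3}}

Theorem \ref{thm:1.1} covers all spaces of rank at least four, and Theorem \ref{thm:1.2} covers all but finitely many spaces of rank two or three. We may therefore assume that $k=1$, $d\in\{2,4\}$ and $l$ is large. By Lemma \ref{lem:k2}, $f$ and $f'$ are matched everywhere. For a unit $a\in\fs$ and a unit vector $X\perp\F\xi$, equation \eqref{eq:Rmat} gives $\bar R(X,aX)a\xi=2\varepsilon\xi$. So Lemma \ref{lem:int} applies. By \eqref{eq:aX}, each operator $a_X\in\fk$ has rank at most two.

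{\bf Case I}: $d=4$.

Every element of $\fk$ is conjugate to a map $Y\mapsto i\tau_0Y-Y\operatorname{diag}(i\tau_1,\dots,i\tau_l)$ with real $\tau_j$. Its rank is at least $2l$ if $\tau_0\ne0$, and is a multiple of four if $\tau_0=0$. Hence all $a_X$ vanish, and $f,f'$ are congruent.

{\bf Case II}: $d=2$.

If the function $\mu$ in \eqref{eqn:placeholder} vanishes identically, then \eqref{eq:aX} shows that all $a_X$ vanish, and $f,f'$ are congruent. Here we use \eqref{eq:AA} in the form
\begin{equation}\label{eqn:placeholder}
a_XY=\mu\ip{V,X}\ip{V,Y}\xi,\qquad X,Y\in U .
\end{equation}
Otherwise, consider the open set where $\mu\ne0$. Since $T=0$, equation \eqref{eq:TD} gives $A(\cD,\cD)=0$ there. For sections $Y,Z$ of $\cD$, it follows that
\[
\ip{\bar\nabla_YZ,\xi}=0,\qquad\ip{\bar\nabla_YZ,J\xi}=-A(Y,JZ)=0 .
\]
Thus $\cD$ is integrable, and its leaves are totally geodesic complex hypersurfaces of $\bar M$. This open set is ruled. \qed

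\end{document}
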